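\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hq}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Atiyah-Jones min-max for Yang-Mills connections\\ and the Yamabe constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

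\begin{document}
\maketitle

\begin{abstract}
We carry out a min-max scheme of Atiyah-Jones type for the $SU(2)$ Yang-Mills energy on closed spin four-manifolds of positive Yamabe constant, with no symmetry assumption. In each charge, a Stiefel-Whitney class of the Dirac index bundle vanishes on the instantons. Its width lies between the squared normalised Yamabe constant and the energy of one instanton. Whenever it is below the latter, it is attained by a non-minimal Yang-Mills connection, and we give a linear criterion for this to happen. The widths then take infinitely many values, unless one of the solutions has pinched self-dual curvature. On anti-self-dual manifolds of positive Yamabe constant we solve a min-max problem exactly: an explicit sphere of instantons of dimension $b_1-1$ has width equal to the squared normalised Yamabe constant, attained by a Yang-Mills connection of Morse index $b_1$.
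\end{abstract}

\section*{Introduction}

Atiyah and Jones \cite{AJ} proposed to compare the topology of the moduli space of instantons over a four-manifold with that of the space of all connections. Over $S^4$ the two agree in a range of degrees which grows with the charge \cite{BHMM}. A class on which they disagree defines a min-max problem, and one hopes that its width is the energy of a Yang-Mills connection which is \emph{non-minimal}, that is, neither self-dual nor anti-self-dual. In particular, an essential $m$-sphere of instantons should produce a solution of Morse index $m+1$. This expectation motivates the work of Gauvrit, Laurain and Rivi\`ere \cite{GLR}. Building on \cite{HS}, they prove that the Morse index is semi-continuous when critical points of the Sacks-Uhlenbeck relaxation converge to a bubble tree. Their theorem controls whatever a min-max produces. It does not say which widths are positive, nor whether anything other than bubbles survives in the limit.

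Minimisation was treated by Sedlacek \cite{Se}, and Taubes \cite{T84,T88,T89} developed a Morse theory in which instantons are glued in to lower the energy. The classical non-minimal solutions \cite{SSU,SS,Pa,Wa} are obtained by imposing symmetries. On the round sphere, gap theorems \cite{GKS,WY} exclude non-minimal solutions whose self-dual energy is at most that of one instanton. We show that on other manifolds of positive scalar curvature, the Atiyah-Jones scheme produces solutions in exactly this range.

Let $(M,h)$ be a closed connected oriented Riemannian four-manifold with Yamabe constant $Y>0$. Set
\[
\E(A)=\frac1{8\pi^2}\int_M|F_A^+|^2,\qquad \y=\frac{Y^2}{384\pi^2}=\Big(\frac{Y}{Y(S^4)}\Big)^2 .
\]
On the $SU(2)$-bundle $E_k$ with $c_2=k$, the Yang-Mills energy is $8\pi^2(k+2\E)$. If $M$ is spin, the coupled Dirac operator is a real operator of index $k$. For $k\ge0$, the \emph{width} $\beta_k$ is the infimum of $\max\E$ over the compact families of connections on $E_k$ whose index bundle has $w_{k+1}\neq0$ (Definition \ref{def:width}).

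Two notions enter the statement. An $\su(2)$-valued self-dual form is \emph{tame} if at each point its signed singular values $\sigma_1\ge\sigma_2\ge|\sigma_3|$ satisfy $\sigma_1\le\sigma_2+\sigma_3$ (Section \ref{sec:prelim}). A connection is tame if $F_A^+$ is. A \emph{Green triple} at $x_0$ is a closed $\su(2)$-valued self-dual form on $M\setminus\{x_0\}$ whose pole is the far field of a self-dual instanton (Section \ref{sec:green}). Green triples solve a linear equation and form an affine space of dimension $3b^+$.

\begin{theorem}\label{thm:main}
Let $(M,h)$ be spin with $Y>0$, and let $k\ge0$.
\begin{enumerate}
\item $\y\le\beta_{k+1}\le\beta_k\le1$.
\item If $\beta_k<1$, there is a non-minimal Yang-Mills connection $A$ on some $E_j$, $0\le j\le k$, with $\E(A)=\beta_k$.
\item If $\beta_k<1$ and none of the connections in 2 is tame, then $\beta_l<\beta_k$ for $l$ large.
\item If at some point no Green triple is tame, then $\beta_l<1$ for $l$ large.
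\end{enumerate}
\end{theorem}

The picture is that of the Yamabe problem, with point 4 in the role of the Aubin-Schoen inequality. On the round sphere $\y=1$, so $\beta_k=1$, and by \cite[Corollary 1.3]{WY} no non-minimal connection attains this width.

\begin{corollary}\label{cor:tri}
Let $(M,h)$ be spin with $Y>0$. Assume that the self-dual harmonic forms are spanned by rational classes, which is automatic if $b_2=0$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There are infinitely many irreducible non-minimal Yang-Mills connections, with pairwise distinct values of $\E$ in $[\y,1)$.
\item[(b)] There is a tame irreducible non-minimal Yang-Mills connection with $\E\in[\y,1)$. If $\chi(M)>0$, its self-dual curvature has a zero.
\item[(c)] There is a tame Green triple at every point. If $\chi(M)\ne2$, each of them has a zero.
\end{enumerate}
\end{corollary}

A zero imposes nine equations at a point of a four-manifold. The strict inequality $\beta_l<1$ can be verified in the following cases.

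\begin{theorem}\label{thm:ex}
Let $M$ be spin.
\begin{enumerate}
\item If $b_2=0$ and $H^1(M;\Z_2)\neq0$, then for every metric with $Y>0$ there is a spin structure for which $\beta_l<1$ for $l$ large.
\item If $b_2=2$ and $\chi(M)\ne2$, for instance if $M=S^2\times S^2$, then $\beta_l<1$ for $l$ large on an open and dense subset of the metrics with $Y>0$.
\end{enumerate}
\end{theorem}

Our last result realises the expectation recalled above, Morse index included, and shows that the Yamabe constant is the right lower bound. Here $M$ need not be spin.

\begin{theorem}\label{thm:asd}
Assume that $W^+=0$ and $Y>0$. Let $h$ be a Yamabe metric and let $A_h$ be its Levi-Civita connection on the $SO(3)$-bundle $\Lambda^+$. Then $\E(A_h)=\y$, and the following holds.
\begin{enumerate}
\item If $b_1=0$, then $A_h$ is an absolute minimiser of the Yang-Mills energy on $\Lambda^+$.
\item If $b=b_1\ge1$, there is a map $\varphi$ from $S^{b-1}$ to the anti-self-dual connections on $\Lambda^+$ such that
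\[
\inf_{\Psi}\ \max_{z\in \overline B^{\,b}}\ \E(\Psi(z))=\y ,
\]
where $\Psi$ runs over the continuous extensions of $\varphi$ to the space of all connections. The infimum is achieved by a disc whose highest point is $A_h$, and $A_h$ is a Yang-Mills connection of Morse index exactly $b$.
\end{enumerate}
The connection $A_h$ is non-minimal unless $(M,h)$ is the round sphere or the Fubini-Study $\overline{\mathbf{CP}}{}^2$.
\end{theorem}

That $A_h$ is Yang-Mills is known \cite{BL,Liu}. What is new in Theorem \ref{thm:asd} is its variational characterisation.

The results stop short of a complete answer. We use $Y>0$ in an essential way. We do not exclude alternative (b), even for generic metrics, so infinitely many solutions are obtained only as one branch of an alternative. We also give no index bound in Theorem \ref{thm:main}.

Several ingredients are borrowed. The use of the Dirac family goes back to \cite{AJ}, and that of the Stiefel-Whitney classes of its real index to Donaldson \cite{Do}. Proposition \ref{prop:zero} is a non-abelian version of Hijazi's inequality \cite{Hij}, proved by the method of \cite{GKS}. See \cite{FL,JB} for magnetic fields. Lemma \ref{lem:glue}, and the idea of adding many instantons to a family, are due to Taubes \cite{T84,T89}. The difference here is that each new instanton must run through a non-contractible loop of gluing angles. This keeps the width positive, and tameness is precisely the obstruction to such a loop lowering the energy. Tameness is a pinched form of the definiteness condition of Fine and Panov \cite{FP}.

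\medskip
The paper is organised as follows. Section 1 defines the widths and proves the lower bound. Section 2 computes the effect of adding an instanton. Sections 3, 4 and 5 prove points 2, 3 and 4 of Theorem \ref{thm:main}. Section 6 contains the applications and Section 7 treats anti-self-dual manifolds. Two lemmas on zeros are proved in the appendix.

\tableofcontents

\section{Preliminaries on the Dirac operator}\label{sec:prelim}

We identify $\su(2)$ with $\Imag\Hq$, with quaternion basis $\e_1,\e_2,\e_3$ and $|\e_a|^2=2$. We use the same norm for $\mathfrak{so}(3)$. On $\R^4=\Hq$, with coordinate $\xi$ and $r=|\xi|$, put $\omega_1=d\xi^0\wedge d\xi^1+d\xi^2\wedge d\xi^3$, and define $\omega_2,\omega_3$ cyclically. Thus $|\omega_a|^2=2$. The spinor bundles $S^\pm$ are labelled so that $\Lambda^+$ acts on $S^+$. We write $\Harm^\pm$ for the harmonic forms in $\Lambda^\pm$, $s$ for the scalar curvature, and $\Delta=-d^*d$. Recall that
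\[
Y=\inf_{u\neq0}\ \|u\|_{L^4}^{-2}\int_M 6|du|^2+su^2 .
\]

\subsection{Tame forms}

Let $E$ be an $SU(2)$-bundle. The bundles $S^\pm\otimes E$ are complexifications of real bundles $V^\pm$ of rank four. The unit vectors $q\in V_x^+$ are the $SU(2)$-isomorphisms $S^+_x\to E_x$. For $\Omega\in\Lambda^+_x\otimes\su(E_x)$ define
\[
\mu(q)=\sum_a\omega_a\otimes q\e_aq^{-1},\qquad \Phi_\Omega(q)=\langle\Omega,\mu(q)\rangle .
\]
Then $\Phi_\Omega$ extends to a quadratic form on $V^+_x$. In suitable frames $\Omega=-\sum\sigma_a\,\omega_a\otimes\e_a$ with $\sigma_1\ge\sigma_2\ge|\sigma_3|$. The eigenvalues of $\frac14\Phi_\Omega$ are then, in increasing order,
\[
-\sigma_1-\sigma_2-\sigma_3,\quad \sigma_2+\sigma_3-\sigma_1,\quad \sigma_1+\sigma_3-\sigma_2,\quad \sigma_1+\sigma_2-\sigma_3 .
\]
Hence $\Omega$ is tame if and only if $\Phi_\Omega$ has at most one negative eigenvalue. If $\Omega\ne0$, the first eigenvalue is negative. A form of rank one is not tame.

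\subsection{Harmonic spinors and the Yamabe constant}

Let $D_A:\Gamma(V^-)\to\Gamma(V^+)$ be the Dirac operator. The bundles $V^\pm$ and the operator $D_A$ also exist for suitable $SO(3)$-bundles over non-spin manifolds, such as $\Lambda^+$. The next proof applies to them unchanged.

\begin{proposition}\label{prop:zero}
If $D_A$ is not surjective, then $\E(A)\ge\y$.
\end{proposition}

\begin{proof}
Let $D_A^*\psi=0$ with $\psi\ne0$, and put $\phi=|\psi|^2$. Clifford multiplication by $F_A^+$ has norm at most $2\sum|\sigma_a|\le\sqrt3\,|F_A^+|$. The Weitzenb\"ock formula gives
\[
\tfrac12\Delta\phi\ge|\nabla\psi|^2+\big(\tfrac s4-\sqrt3\,|F_A^+|\big)\phi .
\]
The refined Kato inequality for harmonic spinors reads $|d\phi|^2\le3\phi|\nabla\psi|^2$. Therefore $u=(\phi+\delta)^{1/3}$ satisfies
\[
6\Delta u\ge\big(s-4\sqrt3\,|F_A^+|\big)\frac{\phi}{\phi+\delta}\,u .
\]
Multiply by $u$ and integrate. Since $u^2\delta/(\phi+\delta)\le\delta^{2/3}$, we obtain
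\[
Y\|u\|^2_{L^4}\le4\sqrt3\,\|F_A^+\|_{L^2}\|u\|_{L^4}^2+C\delta^{2/3}.
\]
Letting $\delta\to0$ gives $Y^2\le48\|F_A^+\|_{L^2}^2=384\pi^2\E(A)$.
\end{proof}

\subsection{The widths}

Until Section \ref{sec:asd}, $M$ is spin. Its signature vanishes by Lichnerowicz's theorem, so $D_A$ has index $k$ on $E_k$.

A \emph{family} of charge $k$ consists of a nonempty compact polyhedron $Z$, an $SU(2)$-bundle $\mathbb E\to Z\times M$ isomorphic to $E_k$ on each slice, and smooth connections $A_z$ on the slices, depending continuously on $z$ in $C^\infty$. We require $\mathbb E$ to be trivial over $Z\times\{x\}$ for one, hence every, point $x$. The operators $D_{A_z}$ define a class $\ind\mathbb E\in KO(Z)$, which depends only on $\mathbb E$ \cite{AS}.

\begin{definition}\label{def:width}
A family of charge $k\ge-1$ is \emph{admissible} if $w_{k+1}(\ind\mathbb E)\neq0$ in $H^{k+1}(Z;\Z_2)$. We set
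\[
\beta_k=\inf\big\{\max_{z\in Z}\E(A_z)\ :\ \text{the family is admissible of charge }k\big\}.
\]
\end{definition}

If $\max\E<\y$, Proposition \ref{prop:zero} shows that $\ind\mathbb E$ is a vector bundle of rank $k$, so the family is not admissible. Thus $\beta_k\ge\y$, and $w_{k+1}$ vanishes on every family of instantons. For $k=-1$ a single connection is admissible. A concentrated self-dual instanton then shows that $\beta_{-1}=1$.

\section{Adding an instanton : energy and index bundle}

The basic anti-self-dual instanton in singular gauge is
\[
a_\lambda=\frac{\lambda^2}{\lambda^2+r^2}\,\vartheta,\qquad\vartheta=\frac{\Imag(\xi\,d\bar\xi)}{r^2}.
\]
It takes values in $\su(S^+)$ and extends smoothly over the origin after a gauge change. At a real point $\xi=r$ we have $\vartheta=-r^{-1}\sum d\xi^a\,\e_a$, and $\vartheta$ is invariant under right multiplication by unit quaternions. Hence $(\vartheta\wedge\vartheta)^+=r^{-2}\sum\omega_a\otimes\e_a$ everywhere, and
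\begin{equation}\label{eq:dipole}
\int_{\R^4}(a_\lambda\wedge a_\lambda)^+=\pi^2\lambda^2\sum_a\omega_a\otimes\e_a .
\end{equation}
Fix a smooth cut-off $\kappa$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In normal coordinates the metric is $\delta+O(r^2)$, while $|F(a_\lambda)|\le C\lambda^2(\lambda^2+r^2)^{-2}$. So for $\lambda\le\rho$ and $\tilde a=\kappa(r/\rho)a_\lambda$,
\begin{equation}\label{eq:err}
|F^+(\tilde a)|\le \frac{C\lambda^2}{\lambda^2+r^2}+C\lambda^2\rho^{-4}\mathbf 1_{\{r\ge\rho\}} .
\end{equation}

Let $A$ be a connection and $q\in V_x^+$ a unit vector. Write $A=d+\alpha$ in the radial gauge centred at $x$ determined by $q$. With $\rho=\lambda^{1/3}$, define
\[
A\#(q,\lambda)=d+\big(1-\kappa(r/\lambda)\big)\alpha+\tilde a
\]
on $B(x,2\rho)$, and $A\#(q,\lambda)=A$ elsewhere. This is a smooth connection whose charge is one more than that of $A$. It depends on $q$ only up to sign.

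\begin{lemma}\label{lem:glue}
For all $K,r_0>0$ there are $\lambda_0,C>0$ with the following property. If $|F_A|+|\nabla_AF_A|\le K$ on $B(x,r_0)$ and $\lambda\le\lambda_0$, then
\[
\big|\E(A\#(q,\lambda))-\E(A)-\tfrac14\lambda^2\Phi_{F_A^+}(q)\big|\le C\lambda^{7/3}.
\]
\end{lemma}

\begin{proof}
We have $|\alpha|\le Cr$. The new self-dual curvature is $F_A^++e+e'$, where
\[
e=(d_A\tilde a+\tilde a\wedge\tilde a)^+=F^+(\tilde a)+[\alpha\wedge\tilde a]^+
\]
and $e'$ is bounded and supported in $\{r\le2\lambda\}$. The bound \eqref{eq:err} holds for $e$ as well, so $\|e+e'\|^2_{L^2}\le C\lambda^{8/3}$. Moreover $\int\langle F_A^+,e'\rangle=O(\lambda^4)$, and
\[
\Big|\int\langle F_A^+,d_A\tilde a\rangle\Big|=\Big|\int\langle d_A^*F_A^+,\tilde a\rangle\Big|\le C\lambda^2\rho .
\]
Finally $F_A^+=F_A^+(x)+O(r)$ in the radial gauge, so \eqref{eq:dipole} gives
\[
\int\langle F_A^+,\tilde a\wedge\tilde a\rangle=\pi^2\lambda^2\Phi_{F_A^+}(q)+O(\lambda^3).
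\]
Expanding $\|F_A^++e+e'\|_{L^2}^2$ and dividing by $8\pi^2$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:index}
Let $z\mapsto(x(z),[q(z)])\in\PP(V^+)$ be continuous, and let $L\to Z$ be the real line bundle spanned by $q(z)$. Let $\mathbb E'$ be obtained from $\mathbb E$ by adding an instanton with these data. Then $\ind\mathbb E'=\ind\mathbb E+L$.
\end{lemma}

\begin{proof}
By excision \cite{AS}, the difference can be computed on the bundle of spheres $T_{x(z)}M\cup\{\infty\}$. Near $x(z)$, the vector $q$ identifies $\mathbb E$ with $S^+_{x(z)}\otimes L$. So the difference is $L$ tensored with the virtual bundle associated with the $Spin(4)$-equivariant index of the basic instanton on $S^4$. The unglued bundle on $S^4$ contributes nothing. For the basic instanton, Proposition \ref{prop:zero} shows that the cokernel vanishes. The kernel is then a real line, on which $Spin(4)$ can only act trivially.
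\end{proof}

Take an admissible family of charge $k$, and a trivial plane subbundle $\Pi$ of $V^+$ over $Z\times\{x\}$. Add an instanton at $x$ with $[q]$ running over $\PP(\Pi)\cong S^1$, at any small scale depending continuously on $z$. We call this \emph{adding a rotating instanton}. The new parameter space is $Z\times S^1$. If $u$ generates $H^1(S^1;\Z_2)$, then
\[
w_{k+2}(\ind\mathbb E')=w_{k+2}(\ind\mathbb E)+w_{k+1}(\ind\mathbb E)\,u\neq0 .
\]
So the new family is admissible of charge $k+1$. Letting the scale tend to zero in Lemma \ref{lem:glue} gives $\beta_{k+1}\le\beta_k$. This proves point 1 of Theorem \ref{thm:main}.

\section{Compactness below the energy of one instanton}

We deform families by the Yang-Mills flow $\partial_tA=-d_A^*F_A$. The flow is gauge equivariant and decreases $\E$. It exists for all time \cite{St,W19}, and depends continuously on smooth initial data. So it preserves admissible families. We use the following two results.

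\begin{itemize}
\item \emph{Compactness} \cite[Theorem 1.3]{W23}. Consider solutions on $[0,1]$ with bounded energy and $\iint|d_A^*F_A|^2\to0$. Up to gauge, a subsequence converges smoothly away from a finite set, at each time in $(0,1]$, to a fixed Yang-Mills connection. The limit extends smoothly over the finite set \cite{U}. The underlying estimates \cite[Lemmas 2.2 and 2.3]{W23} are local, and apply equally to rescalings of $h$ converging to $\R^4$.
\item \emph{Gap} \cite[Theorem 1.1]{GKS}. An $SU(2)$ Yang-Mills connection on $S^4$ with $F^+\not\equiv0$ has $\E\ge1$.
\end{itemize}

\begin{lemma}\label{lem:cpt}
Let $A_n(t)$ be solutions on $E_k$ such that $\E(A_n(0))$ and $\E(A_n(1))$ both tend to $\beta\in(0,1)$. Up to gauge and subsequence, $A_n(1)$ converges smoothly away from a finite set to a non-minimal Yang-Mills connection $A$ on some $E_j$, $0\le j\le k$, with $\E(A)=\beta$.
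\end{lemma}

\begin{proof}
The energy drop tends to zero, so the compactness theorem gives a limit $A$. We claim that $t|F^+_{A_n(t)}|$ is bounded on $M\times[0,1]$.

Suppose it is not. Let $(x_n,t_n)$ be a maximum point and let $Q_n$ be the value of $|F^+|$ there, so that $t_nQ_n\to\infty$. Multiply the metric and the time by $Q_n$, and move $(x_n,t_n)$ to the origin. We get solutions on the time interval $[-1,0]$ with $|F^+|\le2$ and $|F^+|(0,0)=1$, and still $\iint|d_A^*F_A|^2\to0$. They subconverge away from a finite set to a Yang-Mills connection $A'$ on $\R^4$, which extends to $S^4$.

The evolution equation of $F^+$ does not involve $F^-$. It gives
\[
(\partial_t-\Delta)|F^+|\le C|F^+|+C|F^+|^2\le C'|F^+| .
\]
The mean value inequality then bounds $\int_{-1}^0\int_{B_1}|F^+|^2$ from below. By bounded convergence, $F^+_{A'}\not\equiv0$. But $\E(A')\le\beta<1$ by Fatou's lemma. This contradicts the gap theorem and proves the claim.

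Bounded convergence now gives $\E(A)=\beta$. The charge of $A$ is the integer
\[
j=\frac1{8\pi^2}\|F_A^-\|^2_{L^2}-\beta>-1 ,
\]
and $j\le k$ by Fatou's lemma. Hence $j\ge0$, and neither $F^+_A$ nor $F_A^-$ vanishes identically.
\end{proof}

\begin{proof}[Proof of point 2 of Theorem \ref{thm:main}]
Take admissible families with $\max\E\to\beta_k$ and flow them for time $1$. They remain admissible, so each contains a solution with $\E(A(1))\ge\beta_k$. Apply Lemma \ref{lem:cpt} to these solutions.
\end{proof}

\section{Strict decrease of the widths}

In this section $\beta=\beta_k<1$, and no Yang-Mills connection with $\E=\beta$ on $E_j$, $0\le j\le k$, is tame.

\begin{lemma}\label{lem:good}
There is $m\ge1$ with the following property. If a solution of the flow on $E_k$ satisfies $\E(A(0))\le\beta+1/m$ and $\E(A(1))\ge\beta-1/m$, then there is a point $x$ such that, at time $1$,
\begin{itemize}
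\item $|F|+|\nabla F|\le m$ on $B(x,1/m)$,
\item the second eigenvalue of $\Phi_{F^+}$ at $x$ is at most $-1/m$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:cpt} applies to a sequence of counterexamples with $m\to\infty$. The limit is not tame, so its second eigenvalue is negative on an open set. A point of this set where the convergence is smooth satisfies both conditions for $m$ large, a contradiction.
\end{proof}

\begin{proof}[Proof of point 3 of Theorem \ref{thm:main}]
We first fix finitely many gluing sites, independently of the family. Let $\delta>0$ be small in terms of $m$. Choose a $\delta$-net of points $c\in M$ and a $\delta$-net of planes $\Pi\subset\R^4$. For each pair $\nu=(c,\Pi)$ choose a point $x_\nu\in B(c,\delta)$, all these points being distinct. Let $N$ be the number of pairs.

Let $0<\eps<1/m$. Take an admissible family with $\max\E\le\beta+\eps$, flow it for time $1$, and call the result $(A_z)$. Trivialise $V^+$ orthonormally over each $Z\times\{c\}$. Transport the plane $\Pi$ from $c$ to $x_\nu$ along the shortest geodesic, using $A_z$. This gives trivial plane bundles $\Pi_\nu(z)\subset V^+_{x_\nu}$.

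For $n\ge1$, say that $\nu$ is \emph{$n$-good} for $z$ if
\[
|F|+|\nabla F|\le nm\ \text{ on }B(x_\nu,1/2m),\qquad \Phi_{F^+}\le-\frac1{2nm}\ \text{ on the unit circle of }\Pi_\nu(z).
\]
Suppose that $\E(A_z)\ge\beta-1/m$. Take $x$ from Lemma \ref{lem:good} and $c$ within distance $\delta$ of $x$. Take $\Pi$ within $\delta$ of the plane spanned by the first two eigenvectors at $x$, transported to $c$. The bound on $|F|+|\nabla F|$ shows that $\nu=(c,\Pi)$ is $1$-good for $z$, provided $\delta$ was chosen small enough.

By Lemma \ref{lem:glue} there is $\lambda_*>0$, depending only on $m$ and the sites, such that for $\lambda\le2\lambda_*$:
\begin{itemize}
\item the balls $B(x_\nu,2\lambda^{1/3})$ are disjoint,
\item adding an instanton of scale $\lambda$ at a $2$-good site, with any $q\in\Pi_\nu(z)$, lowers $\E$ by at least $\lambda^2/32m$.
\end{itemize}
Choose continuous functions $\phi_\nu:Z\to[0,1]$, equal to $1$ where $\nu$ is $1$-good and vanishing where it is not $2$-good. At each $x_\nu$ add an instanton rotating in $\Pi_\nu$, of scale $\lambda'+\phi_\nu(z)\lambda_*$, where $0<\lambda'<\lambda_*$.

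The result is admissible of charge $k+N$. The changes of $\E$ at the different sites add up. A site with $\phi_\nu(z)>0$ lowers $\E$. A site with $\phi_\nu(z)=0$ changes it by $o(1)$ as $\lambda'\to0$, uniformly on the compact set $Z$. Hence
\[
\beta_{k+N}\le\max\Big(\beta-\frac1m,\ \beta+\eps-\frac{\lambda_*^2}{32m}\Big).
\]
Since $N$ and $\lambda_*$ do not depend on $\eps$, we conclude that $\beta_{k+N}<\beta$.
\end{proof}

\section{Contribution of a small self-dual bubble}\label{sec:green}

We now build admissible families with $\max\E<1$. They consist of one self-dual instanton and many anti-self-dual ones, glued to the trivial connection.

\subsection{Green triples}

Let $\pi^\pm$ be the $L^2$ projections onto $\Harm^\pm$. Let $\mathcal P^\pm=(d^\pm)^*\big(d^\pm(d^\pm)^*\big)^{-1}$, extended by zero on $\Harm^\pm$, so that $d^\pm\mathcal P^\pm=1-\pi^\pm$. These operators have order $-1$ and their kernels are $O(\mathrm{dist}^{-3})$. Therefore, if $r$ is the distance to a point,
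\begin{equation}\label{eq:kernel}
|e|\le\frac{\lambda^2}{\lambda^2+r^2}\quad\Longrightarrow\quad|\mathcal P^\pm e|\le\frac{C\lambda^2}{\lambda+r}.
\end{equation}

Fix $x_0$, normal coordinates at $x_0$, and a cut-off $\kappa_0$ supported near $x_0$. Put
\[
\bar\vartheta=\frac{\Imag(\bar\xi\,d\xi)}{r^2},\qquad \bar a_\lambda=\frac{\lambda^2}{\lambda^2+r^2}\,\bar\vartheta,\qquad\alpha_0=\frac{\kappa_0\bar\vartheta}{r^2}.
\]
Here $\bar a_\lambda$ is the basic self-dual instanton. At each point its curvature is a negative multiple of some $\mu(q)$. The same holds for the flat self-dual form $d(\bar\vartheta/r^2)=\lim\lambda^{-2}F(\bar a_\lambda)$, which has size $r^{-4}$.

\begin{definition}
A \emph{Green triple} at $x_0$ is a closed $\su(2)$-valued self-dual form $\Omega$ on $M\setminus\{x_0\}$ with $\Omega-d\alpha_0=O(r^{-2})$.
\end{definition}

We have $d^-\alpha_0=O(r^{-2})$. The form $\alpha_1=\alpha_0-\mathcal P^-d^-\alpha_0$ has $d^-\alpha_1$ harmonic, so $G=d^+\alpha_1$ is closed. By \eqref{eq:kernel} and interior estimates, $G$ is a Green triple. The difference of two Green triples is closed as a current on $M$, hence harmonic. So the Green triples are the forms $G+\eta$ with $\eta\in\Harm^+\otimes\su(2)$.

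\subsection{Expansion of the energy}

Let $x_1,\dots,x_n$ be distinct points of $M\setminus\{x_0\}$. Let $q_i\in V_{x_i}^+$ be unit vectors for the trivial bundle, and let $t_i>0$. Define $g\in\R$ and $P\in\Harm^+\otimes\su(2)$ by
\begin{equation}\label{eq:gP}
g=\pi^2\sum_it_i\Phi_G(q_i),\qquad\langle P,\eta\rangle_{L^2}=\pi^2\sum_it_i\Phi_\eta(q_i).
\end{equation}

\begin{lemma}\label{lem:exp}
There are constants $C_0,C_1$, independent of these data, and smooth connections $A_\eps$ on $E_{n-1}$, such that as $\eps\to0$
\[
8\pi^2\big(\E(A_\eps)-1\big)\le\eps^2\Big[C_0+2g+\Big(\|P\|+C_1\big(\max_i t_i\textstyle\sum_i t_i\big)^{1/2}\Big)^2\Big]+o(\eps^2).
\]
For data varying in a compact family, $A_\eps$ is continuous and the error is uniform. Its bundle is obtained from $E_{-1}$ by adding instantons with the data $(x_i,[q_i])$.
\end{lemma}

\begin{proof}
Constants $C$ are independent of the data, while the symbols $O$ and $o$ may depend on them. Norms without subscript are $L^2$ norms.

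\emph{Step 1: the self-dual bubble.} Let $\lambda^2=\eps$ and
\[
e_0=F^-(\kappa_0\bar a_\lambda),\qquad b=-\mathcal P^-e_0,\qquad B=\kappa_0\bar a_\lambda+b .
\]
By the mirror image of \eqref{eq:err} and by \eqref{eq:kernel}, $\|b\|_{L^\infty}\le C\sqrt\eps$ and $\|b\|\le C\eps$. Also $\|\kappa_0\bar a_\lambda\|\le C\sqrt\eps$. We have
\[
F_B^-=\pi^-e_0+R_0,\qquad R_0=\big([\kappa_0\bar a_\lambda\wedge b]+b\wedge b\big)^- .
\]
Hence $\|R_0\|\le C\eps$, $\|R_0\|_{L^1}\le C\eps^{3/2}$, and $R_0=O(\eps^2)$ away from $x_0$. As $B$ has charge $-1$,
\begin{equation}\label{eq:B}
\|F_B^+\|^2=8\pi^2+\|F_B^-\|^2\le8\pi^2+C_0\eps^2 .
\end{equation}
Moreover $B/\eps\to\alpha_1$ smoothly away from $x_0$, so $F_B^+/\eps\to G$ there.

\emph{Step 2: the anti-self-dual bubbles.} Let $\lambda_i^2=\eps t_i$. Let $\tilde a_i$ be the instanton $q_ia_{\lambda_i}q_i^{-1}$ centred at $x_i$, cut off at a radius independent of $\eps$. Choose this radius so that the supports are disjoint and avoid a neighbourhood of $x_0$. Put
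\[
\tilde a=\sum_i\tilde a_i,\qquad c=-\mathcal P^+F^+(\tilde a),\qquad\Gamma=\tilde a+c .
\]
By \eqref{eq:err} and \eqref{eq:kernel},
\[
\|c\|_{L^\infty}\le C\max\lambda_i+O(\eps),\qquad\|c\|=O(\eps),\qquad\|\tilde a\|^2\le C\sum\lambda_i^2 .
\]
Harmonic forms are orthogonal to $d\tilde a$, so \eqref{eq:dipole} gives $\pi^+F^+(\tilde a)=\eps P+o(\eps)$. Since $F^+(\Gamma)=\pi^+F^+(\tilde a)+([\tilde a\wedge c]+c\wedge c)^+$, we get
\begin{equation}\label{eq:Gamma}
\|F^+(\Gamma)\|\le\eps\Big(\|P\|+C_1\big(\max t_i\textstyle\sum t_i\big)^{1/2}\Big)+o(\eps).
\end{equation}
Near $x_0$, both $\Gamma$ and $d\Gamma$ are $O(\eps)$. We also have $\|d\Gamma\|_{L^1}\to0$. Indeed $\|d\tilde a\|_{L^1}=O(\eps|\log\eps|)$ and $\|dc\|\le C\|F^+(\tilde a)\|\to0$.

\emph{Step 3: the interaction.} For $A=B+\Gamma$,
\[
\|F_A^+\|^2=\|F_B^+\|^2+2\langle F_B^+,d_B\Gamma\rangle+2\langle F_B^+,\Gamma\wedge\Gamma\rangle+\|F^+(\Gamma)+[B\wedge\Gamma]^+\|^2 .
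\]
Near $x_0$ we have $\Gamma=O(\eps)$, and elsewhere $B=O(\eps)$. Both are $O(\sqrt\eps)$ in $L^2$, so $\|[B\wedge\Gamma]\|=O(\eps^{3/2})$.

The Bianchi identity gives $\langle F_B^+,d_B\Gamma\rangle=\langle F_B^-,d_B\Gamma\rangle$. There are no boundary terms: near $x_0$ the form $\Gamma$ is bounded and $F_B\in L^2$, while near $x_i$ the curvature $F_B$ is bounded and $\Gamma=O(1/r)$. Since $\pi^-e_0$ is orthogonal to $d\Gamma$,
\[
\langle F_B^-,d_B\Gamma\rangle=\langle R_0,d\Gamma\rangle+\langle F_B^-,[B\wedge\Gamma]\rangle=o(\eps^2).
\]
Here the first term is $O(\eps^{5/2})$ near $x_0$ and $O(\eps^2)\|d\Gamma\|_{L^1}$ elsewhere, and the second is $O(\eps^{5/2})$.

The form $F_B^+$ is bounded in $L^2$ and tends to zero away from $x_0$, so it tends to zero in $L^1$. Thus a neighbourhood of $x_0$ contributes $o(\eps^2)$ to $\langle F_B^+,\Gamma\wedge\Gamma\rangle$. Elsewhere $F_B^+=\eps G+o(\eps)$, and $\Gamma\wedge\Gamma=\tilde a\wedge\tilde a+O(\eps^{3/2})$ in $L^1$. By \eqref{eq:dipole},
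\[
\langle F_B^+,\Gamma\wedge\Gamma\rangle=\eps^2g+o(\eps^2).
\]
Together with \eqref{eq:B} and \eqref{eq:Gamma}, this proves the estimate for $A$.

\emph{Step 4: smoothing.} Near each of $x_0,\dots,x_n$, the connection $A$ is a model instanton plus a bounded $W^{1,2}$ form which is smooth off the point. Cut off this form at a scale $\rho'$. The curvature changes in $L^2$ by an amount which tends to zero with $\rho'$, uniformly in the data. For $\rho'$ small enough we obtain $A_\eps$.
\end{proof}

\subsection{Going below the bubbling level}

For a Green triple $\Omega$, let $\mathcal N(\Omega)$ be the open subset of $\PP(V^+)|_{M\setminus\{x_0\}}$ on which $\Phi_\Omega<0$. Call a loop in $\PP(V^+)$ \emph{odd} if the tautological line bundle is non-trivial on it. If $\Omega$ is not tame, $\mathcal N(\Omega)$ contains a projective line in some fibre, and this is an odd loop. So point 4 of Theorem \ref{thm:main} follows from the next statement.

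\begin{proposition}\label{prop:below}
Let $R^2=C_0+1$. Suppose that $\mathcal N(G+\eta)$ contains an odd loop for every $\eta\in\Harm^+\otimes\su(2)$ with $\|\eta\|\le R$. Then $\beta_l<1$ for $l$ large.
\end{proposition}

\begin{proof}
By compactness there are finitely many smooth odd loops $\ell_1,\dots,\ell_m$ such that each of these sets $\mathcal N(G+\eta)$ contains one of them. For $\theta\in(S^1)^m$ and $t\in(0,\infty)^m$, define $g(t,\theta)$ and $P(t,\theta)$ by \eqref{eq:gP} with $[q_i]=\ell_i(\theta_i)$. Both are linear in $t$.

Fix $\theta$. We have
\[
\max_{\|\eta\|\le R}\ \min_i\ \Phi_{G+\eta}(\ell_i(\theta_i))<0 .
\]
Apply the minimax theorem to this ball and the simplex. It gives $t$, which we may take positive, with $g+R\|P\|<0$. Rescale $t$ so that $g=-R^2$. Then $\|P\|<R$, and therefore
\begin{equation}\label{eq:convex}
C_0+2g+\|P\|^2<-1 .
\end{equation}
This condition is convex in $t$ and open in $\theta$. A partition of unity gives a continuous positive function $t(\theta)$ satisfying it.

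It remains to remove the term with $C_1$ in Lemma \ref{lem:exp}. Take $N$ copies of the system of loops, with independent parameters $\theta^1,\dots,\theta^N$, and give the $j$-th copy the weights $t(\theta^j)/N$. The total $(g,P)$ is an average of pairs satisfying \eqref{eq:convex}, so it satisfies \eqref{eq:convex}. The sum of the weights is bounded independently of $N$, and their maximum is at most $C/N$. For $N$ large, the bracket in Lemma \ref{lem:exp} is thus less than $-\frac12$. Perturb the $Nm$ loops so that their projections to $M$ are pairwise disjoint and the bracket stays less than $-\frac14$.

For $\eps$ small, Lemma \ref{lem:exp} now gives a family of charge $k=Nm-1$ over the torus $(S^1)^{k+1}$, with $\max\E<1$. By Lemma \ref{lem:index}, its index bundle is $L_1+\dots+L_{k+1}-1$, where $L_i$ is the non-trivial line bundle on the $i$-th circle. Hence $w_{k+1}=\prod w_1(L_i)\ne0$, and $\beta_k<1$. The widths are non-increasing, which concludes the proof.
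\end{proof}

\section{Existence of non-minimal connections}

\begin{proof}[Proof of Corollary \ref{cor:tri}]
Suppose that at some point no Green triple is tame. By Theorem \ref{thm:main}, $\beta_l<1$ for $l$ large, and these widths are attained by non-minimal Yang-Mills connections.

A reducible connection has curvature of rank at most one, so it is not tame unless $F^+\equiv0$. Hence if one of our connections is tame, it is irreducible and (b) holds. Otherwise, point 3 of Theorem \ref{thm:main} shows that the widths take infinitely many values in $[\y,1)$. A reducible Yang-Mills connection has $\E=\|\pi^+c\|^2$, where $c$ is the harmonic representative of an integral class. By the rationality assumption, these projections form a discrete set, so only finitely many such values lie below $1$. This gives (a).

The statements about zeros are Lemma \ref{lem:euler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
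1. Since $b^+=0$, the only Green triple at $x_0$ is $G$. Its components solve $(d+d^*)\omega=0$, so by \cite{Ba} its zero set has Hausdorff dimension at most two. Let $0\ne a\in H^1(M;\Z_2)$. We can choose a loop $\gamma$ with $a(\gamma)\ne0$ which avoids $x_0$ and the zeros of $G$. Over $\gamma$, the fibres of the open set $\mathcal N(G)$ are nonempty and connected. So $\gamma$ lifts to a loop in $\mathcal N(G)$.

Changing the spin structure by $a$ tensors $V^+$ with the real line bundle defined by $a$. This leaves $\PP(V^+)$ and $\mathcal N(G)$ unchanged, and reverses the parity of the loop. For one of the two spin structures the loop is odd, and Proposition \ref{prop:below} applies.

2. The condition $\beta_l<1$ is open, because admissibility does not depend on the metric and $\max\E$ is continuous in it. For density, note that $b^+=1$. By Lemma \ref{lem:generic}, after an arbitrarily small change of the metric, no triple $G+\eta$ with $\|\eta\|\le R$ has a zero. By Lemma \ref{lem:euler} none of them is tame, and Proposition \ref{prop:below} applies.
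\end{proof}

In case 1, every metric with $Y>0$ therefore satisfies (a) or (b). In case 2, the same holds for a dense set of such metrics. Indeed the map $h\mapsto\Harm^+$ is a submersion \cite[Section 4.3]{DK}, so the rationality assumption holds on a dense set.

\section{Anti-self-dual manifolds : the exact width}\label{sec:asd}

We prove Theorem \ref{thm:asd}. A Yamabe metric exists \cite{LP}. Its scalar curvature $s$ is a positive constant, and $Y^2=s^2\Vol(M)$. The Bochner formula gives $b^+=0$.

On the bundle $\Lambda^+$ we have $E=S^+$ locally. Globally $V^+=\R\oplus\Lambda^+$ and $V^-=T^*M$. Up to constant factors on the summands, $D_{A_h}^*$ is
\[
d+d^*:\Omega^0\oplus\Omega^+\to\Omega^1 .
\]
Its kernel is spanned by the constant section $\mathbf 1$, and its cokernel is the space $\Harm^1$ of harmonic $1$-forms. So $D_A^*$ has index $1-b_1$ for every $A$.

\subsection{A disc of Weyl connections}

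Let $\alpha$ be a closed $1$-form. Write $\alpha=df$ locally, and let $A(\alpha)$ be the Levi-Civita connection of $e^{2f}h$ on $\Lambda^+$, using the isometric identification given by scaling. This defines a global connection, with $A(0)=A_h$.

The curvature of the Levi-Civita connection on $\Lambda^+$ has self-dual part given by $W^+$ and the scalar curvature. Its anti-self-dual part is given by the trace-free Ricci tensor \cite{AHS}. Since $W^+=0$,
\begin{equation}\label{eq:weyl}
\E(A(\alpha))=\frac1{384\pi^2}\int_Ms_\alpha^2,\qquad s_\alpha=s+6d^*\alpha-6|\alpha|^2 .
\end{equation}
The constant is fixed by the round sphere, where $\E(A_h)=1$. In particular $\E(A_h)=\y$. The form $F^+_{A_h}$ is parallel and nonzero, so $A_h$ is Yang-Mills. It is self-dual only if $h$ is Einstein, and then $(M,h)$ is one of the two exceptions in the statement \cite{Hit}.

If $b_1=0$, then $D^*_A$ has a kernel for every $A$, and Proposition \ref{prop:zero} proves point 1. Assume from now on that $b=b_1\ge1$.

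For $\alpha\in\Harm^1$, let $\lambda(\alpha)$ be the principal eigenvalue of the operator
\[
u\longmapsto-6\Delta u-12\langle\alpha,du\rangle+(s-6|\alpha|^2)u .
\]
Let $u_\alpha>0$ be the eigenfunction, normalised in $L^2$. The eigenvalue is simple, so both depend smoothly on $\alpha$. The closed form $\hat\alpha=\alpha+d\log u_\alpha$ satisfies $s_{\hat\alpha}\equiv\lambda(\alpha)$. Integrating this identity gives
\begin{equation}\label{eq:lambda}
\lambda(\alpha)\le s-\frac{6\|\alpha\|^2_{L^2}}{\Vol(M)},\qquad\lambda(0)=s .
\end{equation}
Moreover $\lambda(\alpha)=\max_v\min_Ms_{\alpha+dv}$, as one sees at a minimum point of $v-\log u_\alpha$. Since $s_\alpha$ is pointwise concave in $\alpha$, the function $\lambda$ is concave. Therefore
\[
\mathcal D=\{\alpha\in\Harm^1:\lambda(\alpha)\ge0\}
\]
is a compact convex neighbourhood of $0$ with smooth boundary, hence a $b$-dimensional ball.

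Define $\Psi_0(\alpha)=A(\hat\alpha)$ on $\mathcal D$, and $\varphi=\Psi_0|_{\partial\mathcal D}$. By \eqref{eq:weyl},
\begin{equation}\label{eq:disc}
\E(\Psi_0(\alpha))=\y\,\frac{\lambda(\alpha)^2}{s^2}.
\end{equation}
So $\varphi$ takes values in the anti-self-dual connections. The maximum of $\E\circ\Psi_0$ is $\y$, and it is attained only at $\Psi_0(0)=A_h$.

\subsection{Every filling meets a harmonic spinor}

For a smooth extension $\Psi$ of $\varphi$, consider the map
\[
(z,[\psi])\longmapsto D^*_{\Psi(z)}\psi\qquad\text{on }\mathcal D\times\PP\big(W^{1,2}(V^+)\big).
\]
It is a section of a Hilbert bundle, and is Fredholm of index $b+(1-b)-1=0$. Its zero set is compact by elliptic regularity, also along homotopies. By Proposition \ref{prop:zero} it has no zero over $\partial\mathcal D$. Any two extensions are linearly homotopic, so the number of zeros modulo $2$ does not depend on $\Psi$.

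We count the zeros for $\Psi_0$. By \eqref{eq:disc} and Proposition \ref{prop:zero}, the only one is $(0,[\mathbf 1])$. Locally, $\mathbf 1$ is parallel for the metric $e^{2f}h$ and the connection $A(df)$. Conformal covariance of the Dirac operator gives $D^*_{A(df)}(e^{3f/2}\mathbf 1)=0$, that is
\begin{equation}\label{eq:transv}
D^*_{A(\alpha)}\mathbf 1=-\tfrac32\,\alpha\cdot\mathbf 1 .
\end{equation}
The harmonic part of $\hat\alpha$ is $\alpha$. So the derivative in the directions of $\mathcal D$ maps isomorphically onto the cokernel $\Harm^1$. The zero is transverse, and the count is odd.

Hence every smooth extension contains a connection with $\ker D_A^*\ne0$. By approximation and compactness, so does every continuous one. Proposition \ref{prop:zero} gives $\max\E\circ\Psi\ge\y$, which proves the min-max formula.

\subsection{The Morse index}

By \eqref{eq:lambda} and \eqref{eq:disc}, the Hessian of $\E\circ\Psi_0$ at $0$ is negative definite. As $A_h$ is a critical point, its index is at least $b$.

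Conversely, work with connections of a high Sobolev class. By \eqref{eq:transv} and the implicit function theorem, the connections near $A_h$ with $\ker D_A^*\neq0$ form a submanifold of codimension $b$ through $A_h$. By Proposition \ref{prop:zero}, $A_h$ minimises $\E$ on this submanifold. So the Hessian is non-negative on a subspace of codimension $b$, and the index is at most $b$. This completes the proof of Theorem \ref{thm:asd}.\qed

\appendix
\section{Appendix : zeros of self-dual fields}

Here $M$ is spin with signature zero.

\begin{lemma}\label{lem:euler}
If a connection on $E_j$ is tame and $F^+$ has no zero, then $j=-\chi(M)/2$. If a Green triple is tame and has no zero, then $\chi(M)=2$.
\end{lemma}

\begin{proof}
Where a tame form is nonzero, $\Phi$ has exactly one negative eigenvalue. Its eigenline gives a unit vector $q$ up to sign, hence an isomorphism of $SO(3)$-bundles $\Lambda^+\to\su(E)$. In the first case we get $-4j=p_1(\Lambda^+)=2\chi(M)$.

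In the second case we get a trivialisation of $\Lambda^+$ over $M\setminus\{x_0\}$. Near $x_0$ it is homotopic to the one defined by the leading term $d(\bar\vartheta/r^2)$. So $p_1(\Lambda^+)$ is a universal number. On $S^4=\R^4\cup\{\infty\}$ this leading term is itself a tame Green triple without zeros, since it is the pull-back of a constant form under the inversion. Hence $2\chi(M)=2\chi(S^4)$.
\end{proof}

\begin{lemma}\label{lem:generic}
Assume that $b^+=1$. There are metrics arbitrarily close to $h$ in $C^\infty$ for which no triple $G+\eta$ with $\|\eta\|\le R$ has a zero.
\end{lemma}

\begin{proof}
We perturb $h$ away from $x_0$, keeping the coordinates and the cut-off $\kappa_0$. Section \ref{sec:green} only uses that the metric is $\delta+O(r^2)$ in these coordinates. So the same $C_0$ and $R$ serve for all nearby metrics.

Let $\omega$ be a unit harmonic self-dual form. Put $\Omega_\sigma=G+\omega\otimes\sigma$ for $\sigma\in\su(2)$, with real components $\Omega^1,\Omega^2,\Omega^3$. Choose $r_1$ so small that, for $|\sigma|\le R+1$, the pole dominates on $B(x_0,r_1)$ and the components are pointwise linearly independent there. We perturb the metric in a ball $U\Subset B(x_0,r_1)\setminus\{x_0\}$. For small perturbations, all zeros lie in the compact set $M\setminus B(x_0,r_1)$.

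A variation of the conformal structure is a section $m$ of $\mathrm{Hom}(\Lambda^+,\Lambda^-)$ supported in $U$. The corresponding variations $\dot\Omega^a$ are smooth closed forms on $M$, with anti-self-dual parts $m\Omega^a$.

We claim that, at a zero $p$ of $\Omega_\sigma$, the variations of $m$ and $\sigma$ span $(\Lambda^+_p)^3$. Suppose that $(\zeta_a)$ is orthogonal to all of them. Varying $\sigma$ gives $\langle\zeta_a,\omega(p)\rangle=0$. So there are distributional $1$-forms $\gamma_a$, smooth away from $p$, with $d^+\gamma_a=\zeta_a\delta_p$. Then
\[
0=\sum_a\int\dot\Omega^a\wedge d\gamma_a=\sum_a\langle\dot\Omega^a(p),\zeta_a\rangle-\sum_a\int\langle m\Omega^a,d^-\gamma_a\rangle .
\]
The first sum on the right vanishes by assumption, and $m$ is arbitrary. Hence $\sum\Omega^a\otimes d^-\gamma_a=0$ on $U$, and by independence $d^-\gamma_a=0$ on $U$. The form $d\gamma_a$ is closed and anti-self-dual on $M\setminus\{p\}$, so it vanishes there by unique continuation.

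Thus $d\gamma_a$ is a closed current supported at $p$. The symbol $p_a(v)$ of its top-order part satisfies $v\wedge p_a(v)=0$ for all covectors $v$. If the order is positive, $p_a(v)$ is anti-self-dual, and this equation forces it to vanish. If the order is zero, $p_a$ is a constant $2$-form, and it vanishes again. So $\zeta_a=0$, which proves the claim.

By compactness, finitely many variations $m$ suffice at all zeros with $|\sigma|\le R$. They define a family of metrics $h_t$ for which $(t,p,\sigma)\mapsto\Omega_{t,\sigma}(p)$ is transverse to the zero section for $t$ small. The variables $(p,\sigma)$ have dimension $7$, and there are $9$ equations. By Sard's theorem there is no zero for almost every small $t$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AHS} M. Atiyah, N. Hitchin, I. Singer, Self-duality in four-dimensional Riemannian geometry, \emph{Proc. Roy. Soc. London A} 362 (1978).
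\bibitem{AJ} M. Atiyah, J. Jones, Topological aspects of Yang-Mills theory, \emph{Comm. Math. Phys.} 61 (1978).
\bibitem{AS} M. Atiyah, I. Singer, The index of elliptic operators IV, V, \emph{Ann. of Math.} 93 (1971).
\bibitem{Ba} C. B\"ar, On nodal sets for Dirac and Laplace operators, \emph{Comm. Math. Phys.} 188 (1997).
\bibitem{BL} J.-P. Bourguignon, H. B. Lawson, Stability and isolation phenomena for Yang-Mills fields, \emph{Comm. Math. Phys.} 79 (1981).
\bibitem{BHMM} C. Boyer, J. Hurtubise, B. Mann, R. J. Milgram, The topology of instanton moduli spaces I: the Atiyah-Jones conjecture, \emph{Ann. of Math.} 137 (1993).
\bibitem{Do} S. Donaldson, Connections, cohomology and the intersection forms of 4-manifolds, \emph{J. Differential Geom.} 24 (1986).
\bibitem{DK} S. Donaldson, P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford, 1990.
\bibitem{FP} J. Fine, D. Panov, Symplectic Calabi-Yau manifolds, minimal surfaces and the hyperbolic geometry of the conifold, \emph{J. Differential Geom.} 82 (2009).
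\bibitem{FL} R. Frank, M. Loss, Which magnetic fields support a zero mode?, \emph{J. Reine Angew. Math.} 788 (2022).
\bibitem{GLR} M. Gauvrit, P. Laurain, T. Rivi\`ere, Morse index stability for $p$-Yang-Mills connections, arXiv:2511.20588.
\bibitem{GKS} M. Gursky, C. Kelleher, J. Streets, A conformally invariant gap theorem in Yang-Mills theory, \emph{Comm. Math. Phys.} 361 (2018).
\bibitem{Hij} O. Hijazi, A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors, \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{Hit} N. Hitchin, K\"ahlerian twistor spaces, \emph{Proc. London Math. Soc.} 43 (1981).
\bibitem{HS} M.-C. Hong, L. Schabrun, The energy identity for a sequence of Yang-Mills $\alpha$-connections, \emph{Calc. Var.} 58 (2019).
\bibitem{JB} J. Julio-Batalla, Spinor inequality for magnetic fields on spin manifolds, arXiv:2603.23218.
\bibitem{LP} J. Lee, T. Parker, The Yamabe problem, \emph{Bull. Amer. Math. Soc.} 17 (1987).
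\bibitem{Liu} H. Liu, A self-dual frame formalism of the $SO(3)$ Yang-Mills theory, arXiv:2607.14204.
\bibitem{Pa} T. Parker, Non-minimal Yang-Mills fields and dynamics, \emph{Invent. Math.} 107 (1992).
\bibitem{SS} L. Sadun, J. Segert, Non-self-dual Yang-Mills connections with quadrupole symmetry, \emph{Comm. Math. Phys.} 145 (1992).
\bibitem{Se} S. Sedlacek, A direct method for minimizing the Yang-Mills functional over 4-manifolds, \emph{Comm. Math. Phys.} 86 (1982).
\bibitem{SSU} L. Sibner, R. Sibner, K. Uhlenbeck, Solutions to Yang-Mills equations that are not self-dual, \emph{Proc. Nat. Acad. Sci. USA} 86 (1989).
\bibitem{St} M. Struwe, The Yang-Mills flow in four dimensions, \emph{Calc. Var.} 2 (1994).
\bibitem{T84} C. Taubes, Path-connected Yang-Mills moduli spaces, \emph{J. Differential Geom.} 19 (1984).
\bibitem{T88} C. Taubes, A framework for Morse theory for the Yang-Mills functional, \emph{Invent. Math.} 94 (1988).
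\bibitem{T89} C. Taubes, The stable topology of self-dual moduli spaces, \emph{J. Differential Geom.} 29 (1989).
\bibitem{U} K. Uhlenbeck, Removable singularities in Yang-Mills fields, \emph{Comm. Math. Phys.} 83 (1982).
\bibitem{W19} A. Waldron, Long-time existence for Yang-Mills flow, \emph{Invent. Math.} 217 (2019).
\bibitem{W23} A. Waldron, Uhlenbeck compactness for Yang-Mills flow in higher dimensions, arXiv:1812.10863.
\bibitem{WY} A. Waldron, H. Yin, The Yang-Mills equation near instanton-anti-instanton configurations, arXiv:2604.15200.
\bibitem{Wa} H.-Y. Wang, The existence of nonminimal solutions to the Yang-Mills equation with group $SU(2)$ on $S^2\times S^2$ and $S^1\times S^3$, \emph{J. Differential Geom.} 34 (1991).
\end{thebibliography}

\end{document}
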